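# The density conjecture for activated random walk and the stochastic sandpile in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For activated random walk and the stochastic (Manna) sandpile on $\mathbb Z^d$, $d\ge1$, we prove that the stationary density of the driven-dissipative chain converges to the critical density for fixation. We also prove the hockey-stick law, show that a point source spreads to a Euclidean ball of critical density, and locate the fast-to-slow transition on the torus at the same density. The proof has parallels with Hartarsky's method of local critical densities from bootstrap percolation.

## 1. Introduction

In *activated random walk* (ARW), active particles perform rate-one simple random walks. A particle that is alone falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. In the *stochastic sandpile model* (SSM), a site with at least two particles sends two of them to independent uniform neighbours.

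For either model, let $\rho_c$ be the threshold for local fixation on $\mathbb Z^d$ from i.i.d. Poisson($\rho$) active particles. The *driven-dissipative chain* on a finite set $V$ repeatedly adds an active particle at a uniform site and stabilizes, deleting the particles that leave $V$. The *density conjecture* of Dickman, Muñoz, Vespignani and Zapperi [DMVZ] says that its stationary density on large boxes tends to $\rho_c$. It is the central prediction of their explanation of self-organized criticality.

### Previous results

- For ARW in dimension one, Hoffman, Johnson and Junge proved the conjecture, its point-source and cycle versions [HJJ1], and the hockey-stick law [HJJ2]. Forien [F] gave a second proof, and [JJM] contains refinements. Johnson and Richey [JR] proved a stretched-exponential tail for the subcritical odometer on $\mathbb Z$.
- In all dimensions, $0<\rho_c<1$ for both models [RS, SiT, AFG, CFT]. For ARW, $\rho_c$ is the same for all ergodic active initial laws [RSZ], and a subcritical configuration loses no macroscopic mass from a box [RT].
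- Both models have been analysed on the complete graph [JKM, CF].

To my knowledge, the conjecture was open for ARW in every $d\ge2$ and for the SSM in every $d\ge1$.

### New results

The following theorems hold for both models, for all $d\ge1$ and all $\lambda$. We write $|\sigma|$ for the number of particles in $\sigma$.

**Theorem 1.** Let $\Omega\subset\mathbb R^d$ be nonempty, bounded, open and convex, and let $V=L\Omega\cap\mathbb Z^d$.

(a) For every $\varepsilon>0$ there is $c>0$ such that, for large $L$, a stationary sample $\sigma$ of the driven-dissipative chain satisfies
$$\mathbb P\big(\,\big||\sigma|/|V|-\rho_c\big|>\varepsilon\big)\le e^{-L^c}.$$

(b) For the chain $(\sigma_k)$ started empty and every $t\ge0$, $|\sigma_{\lfloor t|V|\rfloor}|/|V|\to\min(t,\rho_c)$ in probability.

**Theorem 2.** Stabilize $n$ active particles started at the origin of $\mathbb Z^d$, and let $\sigma$ be the result. Let $B$ be the centred Euclidean ball of volume $1/\rho_c$. For every $\varepsilon>0$, with probability tending to one, the set of visited sites contains $(1-\varepsilon)n^{1/d}B\cap\mathbb Z^d$ and is contained in $(1+\varepsilon)n^{1/d}B$. For bounded continuous $\psi$,
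$$\frac1n\sum_x\sigma(x)\psi(n^{-1/d}x)\to\rho_c\int_B\psi\quad\text{in probability.}$$

**Theorem 3.** Start from i.i.d. Poisson($\rho$) active particles. Let $T$ be the total number of jumps on the torus $(\mathbb Z/L\mathbb Z)^d$.

(a) If $\rho<\rho_c$, then $T/L^d$ is tight. On $\mathbb Z^d$, the number of jumps from the origin has a stretched-exponential tail.

(b) If $\rho>\rho_c$, then $\mathbb P(T\ge e^{L^c})\to1$ for some $c>0$.

For ARW, these results settle Conjectures 1 and 17 of Levine and Silvestri [LS], their Conjecture 2 with convergence in probability, and their Conjectures 11 and 12 for convex domains. We do not recover the exponential rates known for one-dimensional ARW.

### Method

In subcritical bootstrap percolation, Hartarsky [H] defines *local* critical densities by testing growth near an almost flat infected boundary. He then identifies the global threshold with them, using compactness, growing droplets, sprinkling and renormalisation.

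Here the infected set is the set of used instructions in $\mathbb Z^d\times\mathbb N$, and its boundary is the odometer. We define a local critical density $\rho_*$ by testing whether an almost flat odometer can stop. Below $\rho_*$, we spend a little density to bend local obstacles into paraboloids, glue them, and renormalise. Above $\rho_*$, an entropy bound shows that no odometer can stop at that density, and so a large droplet grows forever. Hence $\rho_*=\rho_c$.

Several ideas are borrowed. The droplet is added by sprinkling, as in [H]. Supersolutions are the stable odometers of [HJJ1], slightly relaxed. Paraboloid tests appear in [CSW, PS], and the gluing of local supersolutions in [DDS]. Walking particles into a prescribed configuration comes from [RSZ]. Lemma 3 is a lamplighter argument, as in [PR]; compare the exact sampling in [CF]. Inequality (9) is a variant of one in [StT].

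## 2. Preliminaries

### Notation and standard estimates

An *$L$-cube* is a translate of $\{1,\dots,L\}^d$. The set $\bar V$ consists of $V$ and its neighbours, and $\|\cdot\|$ is the supremum norm. Put
$$\Delta f(x)=\frac1{2d}\sum_{y\sim x}\big(f(y)-f(x)\big),$$
so that $\Delta|x|^2=1$. Let $G_V=(-\Delta)^{-1}$ with zero values outside $V$.

A quantity is *negligible* if it is at most $e^{-L^c}$ for some $c>0$ and all large $L$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Constants may depend on $d$, $\lambda$ and fixed parameters such as $A$ and $\Omega$. They never depend on configurations or on the initial marks defined below.

If $V$ lies in a cube of side $AL$, then
$$G_V(x,y)\le CL,\qquad G_V1\le CL^2.\tag{1}$$
Thus $\sum_yG_V(x,y)^2\le CL^3$. Let $\eta$ be i.i.d. Poisson($\rho$), or consist of $\lfloor\rho|V|\rfloor$ independent uniform particles, with $\rho\le A$. Chernoff's bound with parameter $L^{-3/2}$ gives
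$$\|G_V(\eta-\rho)\|\le L^{5/3}\quad\text{w.o.p.}\tag{2}$$
We also use the interior gradient estimate [B]. With norms taken over the cube of radius $r$ about $x$,
$$|F(y)-F(x)|\le C\big(\|F\|/r+r\|\Delta F\|\big),\qquad y\sim x.\tag{3}$$

### Stacks

Each site $x$ has independent *jumps* $\xi(x,k)$, $k\ge1$, uniform among its neighbours. It also has *marks* $s(x,k)\in\{0,1\}$, $k\ge0$, independent of the jumps.

- For ARW, the marks with $k\ge1$ are i.i.d. Bernoulli($p$), where $p=\lambda/(1+\lambda)$.
- For the SSM, $s(x,k+1)=1-s(x,k)$.

The *initial marks* $s(\cdot,0)$ are arbitrary unless specified, and may depend on the initial configuration. They are *stationary* if they are independent of it and i.i.d., Bernoulli($p$) for ARW and Bernoulli($1/2$) for the SSM.

An *odometer* is a finitely supported function $a:\mathbb Z^d\to\{0,1,\dots\}$. Its net inflow is
$$\mathsf Da(x)=\#\{(y,k):1\le k\le a(y),\ \xi(y,k)=x\}-a(x).$$
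Configurations $\eta$ are integer-valued and may be negative. An odometer $v$ is a *supersolution for $\eta$ on $V$* if
$$\eta(x)+\mathsf Dv(x)\le s(x,v(x))\qquad(x\in V).$$
This condition involves only $\bar V$, and it has the following property.

**(M)** The inequality at $x$ is preserved when $v$ is decreased at sites other than $x$.

Supersolutions on a finite set exist almost surely: walk the particles out of it one at a time.

Starting from $a=0$, call an increment of $a(x)$, $x\in V$, *allowed* if $\eta(x)+\mathsf Da(x)>s(x,a(x))$. By (M), allowed increments never exceed a supersolution. Every maximal sequence of them therefore ends at the least supersolution, which we denote $u_{\eta,V}$. It vanishes outside $V$ and is nondecreasing in $\eta$ and $V$. If $\eta\ge0$, the final configuration $\sigma=\eta+\mathsf Du_{\eta,V}$ takes values in $\{0,1\}$ on $V$.

The usual sitewise constructions [RS, R] correspond to the following *standard* initial marks.

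- For ARW, $s(x,k)=1$ means that a sleep instruction lies between jumps $k$ and $k+1$. Initial marks are i.i.d. Bernoulli($p$), except that they equal $1$ at initially sleeping particles. A lone particle makes jump $k+1$ only if $s(x,k)=0$.
- For the SSM, all initial marks equal $1$. A toppling consists of two allowed increments.

Both models make only allowed increments and stop at a supersolution, so $u_{\eta,V}$ counts their jumps. We use two standard facts [RS, R]. Fixation is equivalent to almost sure finiteness of $u_\eta=\sup_Vu_{\eta,V}$. Also, $k$ steps of the driven chain can be performed by adding all $k$ particles and then stabilizing.

A *stopping odometer* is built by finitely many increments, where each decision depends only on independent randomness and on stack entries of index at most the current odometer. Given the history of a stopping odometer $a$, the stacks shifted by $a$ are again stacks as above, with initial marks $s(\cdot,a(\cdot))$.

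If $\eta+\mathsf Da\le\tau$ on $V$ and $w$ is a supersolution for $\tau$ in the shifted stacks, then $a+w$ is a supersolution for $\eta$. Conversely, if $v\ge a$ is a supersolution for $\eta$, then $v-a$ is one for $\eta+\mathsf Da$ in the shifted stacks.

## 3. Three lemmas

In this section $V$ lies in a cube of side $AL$. Define the *noise* of an odometer by $N_Va=G_V(\mathsf Da-\Delta a)$, so that
$$\mathsf Da=\Delta(a-N_Va)\quad\text{on }V.\tag{4}$$

**Lemma 1 (noise).** For a stopping odometer $a$, w.o.p. $\|N_Va\|\le(L^2+\max_{\bar V}a)^{4/5}$.

*Proof.* Fix $z\in V$ and let $f=G_V(z,\cdot)$. Then
$$N_Va(z)=\sum_y\sum_{k=1}^{a(y)}\big[f(\xi(y,k))-f(y)-\Delta f(y)\big].$$
In the order of the increments, this is a stopped martingale. A term at $y$ is bounded by $c_y=2\max_{y'\sim y}|f(y')-f(y)|$, and
$$\sum_yc_y^2\le C\langle f,-\Delta f\rangle=CG_V(z,z)\le CL.$$
The exponential supermartingale gives
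$$\mathbb P\big(|N_Va(z)|>t,\ \max_{\bar V}a\le H\big)\le2e^{-ct^2/(HL)}.$$
Take $H=2^jL^2$ and $t=(H/2)^{4/5}$. The bound becomes $2\exp(-c\,2^{3j/5}L^{1/5})$. Sum over $j\ge0$ and $z$. ∎

**Lemma 2 (reset).** Let $\eta,\tau:V\to\mathbb Z$ and $g:\bar V\to[0,AL^2]$ be deterministic, with $\eta+\Delta g\le\tau$ on $V$. There is a stopping odometer $\varphi\ge g$ on $\bar V$ such that $\eta+\mathsf D\varphi\le\tau$ on $V$ and, w.o.p., $\varphi\le g+L^{5/3}$.

*Proof.* Start from $\varphi=\lceil g\rceil$. While some $x\in V$ has $\eta+\mathsf D\varphi>\tau$, increment $\varphi(x)$. Each excess particle walks until it fills a deficit or leaves $V$, so the procedure terminates.

Let $W$ be the set of sites incremented after the start. On $W$ we end with $\eta+\mathsf D\varphi=\tau$. By (4), $\varphi-N_V\varphi-g$ is subharmonic on $W$. On $\bar V\setminus W$ it is at most $1+\|N_V\varphi\|$. The maximum principle gives
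$$\varphi\le g+1+2\|N_V\varphi\|.$$
With Lemma 1, this yields first $\|\varphi\|=O(L^2)$ and then $\|N_V\varphi\|=O(L^{8/5})$. ∎

**Lemma 3 (refresh).** For an $L$-cube $Q$ there is a stopping odometer $r$ on $\bar Q$ such that $\mathsf Dr=0$ on $Q$ and, w.o.p., $r\le L^{5/3}$. The stacks on $Q$ shifted by $r$ are within negligible total variation distance of stacks with stationary initial marks.

*Proof.* Embed $\bar Q$ in a torus of odd side $L+2$ or $L+3$. Run a simple random walk $X$ on this torus from a point outside $Q$. It takes its directions from the stacks in $\bar Q$ and from independent randomness elsewhere. Run it for $2n$ steps, where $n=\lceil L^{d+3/2}\rceil$, and then until it is outside $Q$. Let $r(x)$ count the departures from $x\in\bar Q$. Then $\mathsf Dr=0$ on $Q$.

W.o.p. the walk takes at most $3n$ steps. Its transition probabilities at time $t$ are at most $C(t^{-d/2}+L^{-d})$. From any starting point, the expected number of visits to a site in $3n$ steps is thus $O(L^{3/2})$. By the Markov property this number has an exponential tail on that scale. Hence $r\le L^{5/3}$ w.o.p.

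Call $i<n$ a *backtrack at $x$* if $X_{2i}=X_{2i+2}=x$ and $X_{2i+1}=x\pm e_1$. The chain $(X_{2i})$ is symmetric and irreducible. It has diameter $O(L)$, and its nonzero transition probabilities are bounded below. The commute-time identity bounds its mean hitting times by $CL^{d+1}$. So the event $\mathcal C$ that every site has a backtrack holds w.o.p.

On $\mathcal C$ we have $r\ge1$ on $Q$. This proves the lemma for ARW, because the walk does not depend on the marks.

For the SSM, condition on the path with the signs of its backtracks erased. The signs are independent and fair. Flipping one at $x$ changes $r$ modulo $2$ by $\delta_{x+e_1}+\delta_{x-e_1}$. The restrictions of these vectors to $Q$ span $\mathbb F_2^Q$, since steps of $2e_1$ lead from any site of $Q$ to a site outside it. Given $\mathcal C$, the parity of $r$ on $Q$ is therefore uniform. ∎

## 4. The local critical density

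Call $(L,\rho,h)$ *good* if, for an $L$-cube $Q$, there are deterministic $\tau:Q\to\mathbb Z$ and $b:\bar Q\to[-h,h]$ such that
$$\tau+\Delta b\ge\rho\ \text{ on }Q,\qquad \mathbb P(\|u_{\tau,Q}\|\le h)\ge\tfrac12,$$
where the initial marks are stationary. Goodness is preserved by decreasing $\rho$ or increasing $h$. Define
$$\rho_*=\sup\{\rho\in[0,1]:\text{ for every }\delta>0,\ (L,\rho,\delta L^2)\text{ is good for infinitely many }L\}.$$

Let $Q$ be an $L$-cube with centre $z$. An *$\varepsilon$-barrier of thickness $e$* on $Q$ is a supersolution $v$ for $\eta$ on $Q$ with
$$\varepsilon|x-z|^2\le v(x)\le\varepsilon|x-z|^2+e\qquad(x\in\bar Q).$$
It is at least $\varepsilon L^2/4$ on $\bar Q\setminus Q$.

**Lemma 4.** Let $(L,\rho,h)$ be good, with $h\ge L^{5/3}$. Let $0<\varepsilon\le\rho\le1$, and let $K\ge1$ be an integer with $Kh\le L^2$. If $\eta$ is i.i.d. Poisson($\rho-\varepsilon$), then $Q$ has an $\varepsilon$-barrier of thickness $8Kh$, except with probability $(2/3)^K$ plus a negligible term. That term is uniform in the parameters.

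*Proof.* Take $\tau,b$ from the definition of goodness. Condition on $\eta$ and the initial marks. By (2), we may assume that $b'=G_Q(\eta-\rho+\varepsilon)$ has norm at most $h$. For $0\le j<K$ put
$$g_j=\varepsilon|x-z|^2+b'-b+(2+3j)h.$$
Then $\varepsilon|x-z|^2\le g_j\le CL^2$, and $\eta+\Delta g_j=\rho-\Delta b\le\tau$.

Attempt $j$ has three steps. First apply Lemma 2 to $g_j$ in the original stacks, obtaining $\varphi_j$. Then apply Lemma 3 in the stacks shifted by $\varphi_j$, obtaining $r_j$. Finally let $w_j$ be $u_{\tau,Q}$ in the stacks shifted by $\varphi_j+r_j$. The sum $\varphi_j+r_j+w_j$ is a supersolution for $\eta$.

W.o.p., $\varphi_j\le g_j+h$ and $r_j\le h$ for every $j$. If also $w_j\le h$ for some $j$, the corresponding sum is the required barrier. Consider
$$F_j=\{\varphi_j\le g_j+h,\ r_j\le h,\ \|w_j\|>h\}.$$
This event is determined by the auxiliary randomness of attempt $j$ and the entries of index at most $g_j+3h=g_{j+1}$. Since $\varphi_j\ge g_j$, Lemma 3 and goodness give $\mathbb P(F_j\mid F_0,\dots,F_{j-1})\le2/3$ for large $L$. ∎

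**Lemma 5.** Let $V$ be finite and $u=u_{\eta,V}$.

(a) Suppose a family of $L$-cubes has $\varepsilon$-barriers of thickness $\varepsilon L^2/8$, and every site of $V$ is within distance $L/4$ of one of their centres. Then $u\le\varepsilon L^2/4$.

(b) If $v$ is a supersolution on $Q$ and $u\le v$ on $\bar Q\setminus Q$, then $u\le v$ on $Q$.

*Proof.* (a) At each $x\in V$ take the minimum of the barriers whose closed cubes $\bar Q$ contain $x$, and take $0$ outside $V$. This minimum is at most $3\varepsilon L^2/16$. It is therefore attained by a cube that contains $x$ itself. By (M), the minimum is a supersolution on $V$.

(b) By (M), replacing $u$ with $\min(u,v)$ on $Q$ gives a supersolution on $V$. ∎

**Proposition 6.** Let $\eta$ be i.i.d. Poisson($\rho$), with $\rho<\rho_*$ or $\rho=0$. For arbitrary initial marks, w.o.p. $u_\eta\le CL^{1.9}$ on any given $L$-cube.

*Proof.* The case $\rho=0$ is trivial. An $ML$-cube can be covered as in Lemma 5(a) by $(C_dM)^d$ cubes of side $L$. Fix integers $M,K$ with
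$$(C_dM)^d(2/3)^K\le\tfrac14,\qquad16K\le M^{5/3},\qquad M^{1/10}\ge8d.$$

*Renormalisation.* Suppose that $(L,\rho',h)$ is good, $L$ is large, $h\ge L^{5/3}$, and $\varepsilon:=64Kh/L^2\le\rho'\le1$. We claim that $(ML,\rho'-\varepsilon,M^{5/3}h)$ is good.

Take stationary initial marks, a Poisson($\rho'-\varepsilon$) configuration $\tau$, and an $ML$-cube $Q'$. By Lemmas 4 and 5(a), and by (2), with probability at least $1/2$,
$$\|u_{\tau,Q'}\|\le16Kh,\qquad\|G_{Q'}(\tau-\rho'+\varepsilon)\|\le(ML)^{5/3}.$$
Some deterministic $\tau$ therefore satisfies the second inequality, and satisfies the first with probability at least $1/2$. Taking $b=G_{Q'}(\tau-\rho'+\varepsilon)$ proves the claim.

Choose $\rho<\rho_1<\rho_2<\rho_*$. Iterate the claim from a good triple $(L_0,\rho_2,\delta L_0^2)$, with $\delta$ small and then $L_0$ large. The total loss of density is $64K\delta\sum_kM^{-k/3}<\rho_2-\rho_1$. Thus $(L_k,\rho_1,h_k)$ is good for every $k$, where $L_k=M^kL_0$ and $L_k^{5/3}\le h_k=O(L_k^{5/3})$.

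*Descent.* Let $Q_k$ be an $L_k$-cube centred as close as possible to the origin. For large $k$, apply Lemma 4 to $(L_k,\rho+\varepsilon_k,h_k)$, with $\varepsilon_k=L_k^{-1/10}$ and $\lceil L_k^{1/10}\rceil$ attempts. Except with probability negligible in $L_k$, the cube $Q_k$ has an $\varepsilon_k$-barrier $v_k$ of thickness $O(L_k^{1.8})$. It satisfies $v_k\ge L_k^{1.9}/4$ on $\bar Q_k\setminus Q_k$, and
$$v_k\le\big(dM^{-1/10}+o(1)\big)L_{k-1}^{1.9}\le L_{k-1}^{1.9}/4\quad\text{on }\bar Q_{k-1}.$$
By Lemma 5(b), the bound "$u_{\eta,V}\le L_k^{1.9}/4$ on $\bar Q_k$" passes from $k$ to $k-1$. For any finite $V$, this bound holds for large $k$. So if the barriers exist for all $k>k_0$, then $u_\eta\le L_{k_0}^{1.9}/4$ on $Q_{k_0}$. A union bound and a translation finish the proof. ∎

**Corollary 7.** Let $V$ lie in a cube of side $AL$, and let $\rho<\rho_*$ or $\rho=0$. Suppose $\eta$ and $g:\bar V\to[0,AL^2]$ are deterministic, with $\eta+\Delta g\le\rho$ on $V$. Then w.o.p. $u_{\eta,V}\le g+CL^{1.9}$.

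*Proof.* Sample an independent Poisson($\rho$) configuration $\tau$. By (2), w.o.p. Lemma 2 applies to $\eta$, $\tau$ and $g+G_V(\rho-\tau)+L^{5/3}$. Add to the resulting $\varphi$ the odometer $u_{\tau,V}$ in the shifted stacks, which Proposition 6 bounds. The sum is a supersolution for $\eta$. ∎

## 5. Incompressibility

We now show that a macroscopically positive odometer cannot leave a density above $\rho_*$. Each small cell obstructs a given profile with probability at least $1/3$. The main task is to count profiles efficiently enough for a union bound.

**Lemma 8.** Fix $\rho\in(\rho_*,1]$. For all sufficiently small $\delta>0$, every $A$, and all large $L$, the following holds. Let $Q$ be an $\ell$-cube with $L^{0.9}\le\ell\le L$. Let $\eta$ and $g:\bar Q\to[3\delta\ell^2,AL^2]$ be deterministic, with $\eta+\Delta g\ge\rho$ on $Q$. Then the event
$$E(Q,g)=\{\text{some supersolution }v\text{ for }\eta\text{ on }Q\text{ has }|v-g|\le2\delta\ell^2\text{ on }\bar Q\}$$
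has probability at most $2/3$.

*Proof.* By the definition of $\rho_*$, for small $\delta$ the triple $(\ell,\rho,6\delta\ell^2)$ is not good for any large $\ell$. On $\bar Q$ let $a=\lfloor g-3\delta\ell^2\rfloor$, and put
$$\tau=\eta+\mathsf Da,\qquad b=g-a+N_Qa.$$
By (4), $\tau+\Delta b\ge\rho$ on $Q$. By Lemma 1, w.o.p. $\|N_Qa\|=O(L^{8/5})=o(\ell^2)$, and then $\|b\|\le6\delta\ell^2$.

Condition on the entries up to $a$, and apply Lemma 3 to obtain $r$. Let $w$ be $u_{\tau,Q}$ in the stacks shifted by $a+r$. Since the triple is not good, $\mathbb P(\|w\|\le6\delta\ell^2)\le1/2+o(1)$.

If $E(Q,g)$ occurs and $r\le\ell^{5/3}$, then $v\ge a+r$ on $\bar Q$. Hence $w\le v-a-r\le6\delta\ell^2$. ∎

The next lemma is deterministic. It takes place on an $L$-cube with periodic boundary conditions, where we write $P_t=e^{t\Delta}$. The *$\ell$-cells* are $\lfloor L/\ell\rfloor^d$ disjoint $\ell$-cubes packed from one corner.

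**Lemma 9.** Fix $A\ge1$ and $\delta\in(0,1)$. There is $J$ such that, for large $L$, there are scales $\ell_1,\dots,\ell_J\in[L^{0.9},L^{0.95}]$ and sets of functions $\mathcal N_1,\dots,\mathcal N_J$ with the following properties.

1. $\log|\mathcal N_k|\le\delta(L/\ell_k)^d$.
2. Suppose $\|F\|\le AL^2$ and $\|\Delta F\|\le A$. Then there are $k$ and $\Psi\in\mathcal N_k$ such that, with $\ell=\ell_k$ and $S=\ell^2\log L$, all but $\delta(L/\ell)^d$ of the $\ell$-cells $Q$ satisfy
$$|F-\Psi|\le\delta\ell^2\quad\text{and}\quad|\Delta\Psi-P_S\Delta F|\le\delta\quad\text{on }\bar Q.$$

*Proof.* Let $\|\cdot\|_2$ be the $L^2$ norm for the uniform probability measure. Take a real orthonormal eigenbasis $(e_j)_{j\ge0}$ of $-\Delta$ with nondecreasing eigenvalues $\theta_j$. Then $\theta_j\asymp j^{2/d}L^{-2}$. Write $f=\Delta F$. The coefficients satisfy $f_j=-\theta_jF_j$ and $\sum f_j^2\le A^2$. We will choose a small $\kappa>0$, and then $J$ large.

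*Choice of scale.* Let $\ell_k=\lceil L^{0.9}\rceil\lceil\log L\rceil^{5k}$. The *bands*
$$I_k=\{j:(\log L)^{-4}\le\theta_j\ell_k^2\le(\log L)^4\}$$
are disjoint. Hence some $k\le J$ has $\sum_{j\in I_k}f_j^2\le A^2/J$. Put $\ell=\ell_k$, $m=(L/\ell)^d$ and $n=\lceil\delta m/6\rceil$. Then $\theta_n\ell^2\asymp\delta^{2/d}$, so $n\in I_k$.

*Rounding.* For $j\le n$, round $F_j$ towards zero to a multiple $qa_j$ of $q=\kappa\ell^2/\sqrt n$. Let $\Phi=q\sum_{j\le n}a_je_j$. For large $J$,
$$\sum_{j\in I_k,\ j\le n}(j/n)^{4/d}a_j^2\le\frac{CA^2}{J\theta_n^2q^2}\le n.$$
The number of integer vectors obeying this constraint is at most
$$e^n\prod_{j=1}^n\sum_{a\in\mathbb Z}e^{-(j/n)^{4/d}a^2}\le e^n\prod_{j=1}^n3(n/j)^{2/d}\le e^{5n}.$$
Below the band there are $O(m(\log L)^{-2d})$ indices, and each has at most $L^C$ possible values of $a_j$. So there are at most $e^{5n+o(m)}\le e^{\delta m}$ possible functions $\Phi$. Let $\mathcal N_k$ consist of the corresponding $\Psi=P_t\Phi$, where $t=\delta\ell^2/(2A)$.

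*Approximation.* Separate the rounding error, the rest of the band, and the indices above the band. For large $J$ and $L$,
$$\|F-\Phi\|_2\le2\kappa\ell^2+\frac A{\sqrt J\,\theta_n}+\frac{A\ell^2}{(\log L)^4}\le3\kappa\ell^2.$$
The multiplier $\mathbf 1_{j\le n}-e^{-(S-t)\theta_j}$ has modulus at most $1$, and is $o(1)$ outside the band. Therefore
$$\|\Delta\Phi-P_{S-t}f\|_2\le2\kappa\ell^2\theta_n+A/\sqrt J+o(1)\le C\kappa.$$
Jensen's inequality and the heat kernel bound $P_t(x,y)\le Ct^{-d/2}e^{-c|x-y|/\sqrt t}$ give, for any function $H$,
$$\sum_Q\max_{\bar Q}|P_tH|^2\le C(A,\delta)\,m\,\|H\|_2^2.\tag{5}$$
Finally, $\|F-P_tF\|\le tA=\delta\ell^2/2$, and
$$F-\Psi=(F-P_tF)+P_t(F-\Phi),\qquad\Delta\Psi-P_Sf=P_t(\Delta\Phi-P_{S-t}f).$$
By (5) and Markov's inequality, at most $C'(A,\delta)\kappa^2m$ cells fail. Choose $\kappa$ to make this at most $\delta m$. ∎

**Proposition 10.** Fix $\varepsilon,A>0$. Let $\Lambda$ be an $L$-cube and let $\eta:\Lambda\to\mathbb Z$ be deterministic. W.o.p. there is no supersolution $v$ for $\eta$ on $\Lambda$ such that

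- $\varepsilon L^2\le v\le AL^2$ on $\bar\Lambda$, and $\|N_\Lambda v\|\le L^{5/3}$;
- $\sigma=\eta+\mathsf Dv$ is nonnegative on $\Lambda$, with average at least $\rho_*+\varepsilon$.

*Proof.* As $\sigma\le1$, we may assume $\rho_*+\varepsilon\le1$. Put $\rho=\rho_*+\varepsilon/4$, and take $\delta\le\varepsilon/100$ small enough for Lemma 8.

Suppose that $v$ exists, and let $F=v-N_\Lambda v-G_\Lambda\eta$. Then $\Delta F=\sigma\in[0,1]$ on $\Lambda$, and $F=v$ on $\bar\Lambda\setminus\Lambda$. Hence $\|F\|\le CL^2$.

Let $\Lambda'$ be the set of sites at distance at least $2\gamma L$ from $\Lambda^c$. Fix $\gamma$ so small that $|\Lambda\setminus\Lambda'|\le\varepsilon L^d/4$. Let $\chi$ be a smooth cutoff on scale $L$, equal to $1$ at distance at least $\gamma L$ from $\Lambda^c$ and to $0$ at distance at most $\gamma L/2$. By (3), $\Delta(\chi F)$ is bounded by a constant. Apply Lemma 9 to $\chi F$, viewed periodically, to obtain $\ell$ and $\Psi$. Put
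$$m=(L/\ell)^d,\qquad g=\Psi+G_\Lambda\eta.$$

Consider a cell $Q$ that meets $\Lambda'$ and is not exceptional in Lemma 9. On $\bar Q$ we have $|v-g|\le2\delta\ell^2$, so $E(Q,g)$ occurs. Since $\sqrt S=o(L)$, we also have $|\Delta\Psi-P_S\sigma|\le\delta+o(1)$ on $Q$.

The function $P_S\sigma$ takes values in $[0,1]$ and has average at least $\rho_*+\varepsilon$. It is therefore at least $\rho_*+\varepsilon/2$ at $\varepsilon L^d/4$ or more sites of $\Lambda'$. These sites meet at least $\varepsilon m/4$ cells. The oscillation of $P_S\sigma$ on a cell is $O(\ell/\sqrt S)=o(1)$.

Let $\mathcal D(\Psi)$ be the set of cells $Q$ meeting $\Lambda'$ for which $\Delta\Psi\ge\rho$ on $Q$ and $\varepsilon L^2/2\le g\le2AL^2$ on $\bar Q$. We have shown that
$$|\mathcal D(\Psi)|\ge\varepsilon m/5,\quad\text{and }E(Q,g)\text{ occurs for at least }95\%\text{ of the }Q\in\mathcal D(\Psi).\tag{6}$$

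Now fix $\Psi$. The set $\mathcal D(\Psi)$ is deterministic. Since $\eta+\Delta g=\Delta\Psi$, Lemma 8 gives $\mathbb P(E(Q,g))\le2/3$ for each of its cells. The cells split into $2^d$ classes with disjoint closures, and the events within a class are independent. The inequalities of Hölder and Hoeffding bound the probability of (6) by $e^{-c_d\varepsilon m}$.

Choose also $\delta<c_d\varepsilon/2$. Summing over the $J$ scales, with at most $e^{\delta m}$ functions at each, gives a negligible bound. ∎

## 6. Droplets and the proof of Theorem 1

Let $V=L\Omega\cap\mathbb Z^d$ and $G=G_V$. Consider deterministic data $\eta\ge0$ and $\mu:V\to[0,A]$ with $\|G(\eta-\mu)\|\le L^{5/3}$. Put
$$u=u_{\eta,V},\qquad\sigma=\eta+\mathsf Du,\qquad U=G(\mu-\sigma).$$
Let $\mathcal E_L(\gamma)$ be the event that

- $\|u-U\|\le2L^{5/3}$;
- on every cube $\Lambda\subset V$ of side at least $\gamma L$ with $u\ge\gamma L^2$ on $\bar\Lambda$, the average of $\sigma$ is at most $\rho_*+\gamma$.

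For fixed $\gamma>0$ this event holds w.o.p. Indeed, (4) gives $u=G(\eta-\sigma)+N_Vu$. Lemma 1 then yields $\|u\|=O(L^2)$, and noise $O(L^{8/5})$ in $V$ and in all these cubes. Apply Proposition 10 to each of the polynomially many cubes.

Write $\hat\Delta=(2d)^{-1}\sum_i\partial_i^2$.

**Lemma 11.** Take any sequence of data and of outcomes in $\mathcal E_L(\gamma)$, with $L\to\infty$ and $\gamma\to0$. Along a subsequence, $L^{-2}U(L\,\cdot)\to\hat U$ uniformly, and $\mu(L\,\cdot)\to\hat\mu$ and $\sigma(L\,\cdot)\to\hat\sigma$ weakly-$*$. The function $\hat U$ is continuous, nonnegative and zero on $\partial\Omega$. Almost everywhere in $\Omega$,
$$\hat\Delta\hat U=\hat\sigma-\hat\mu,\qquad\hat\sigma\le\rho_*\text{ on }\{\hat U>0\},\qquad\hat\sigma=\hat\mu\text{ on }\{\hat U=0\}.$$

*Proof.* Since $\Delta U$ is bounded, (3) gives equicontinuity in the interior. By convexity, comparison with slabs gives $G1(x)\le CL(1+\operatorname{dist}(x,\partial(L\Omega)))$, which controls the boundary. So subsequential limits exist.

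Summation by parts gives the equation. The two parts of $\mathcal E_L(\gamma)$ give $\hat U\ge0$ and the bound on $\hat\sigma$. Finally, $\hat U\in W^{2,2}_{\rm loc}$ by elliptic regularity. The second derivatives of such a function vanish almost everywhere on its zero set. ∎

**Proposition 12 (dichotomy).** Fix $\rho>\rho_*$ and $\varepsilon>0$. If $\mu\ge\rho$, then w.o.p.
$$\|u\|\le\varepsilon L^2\qquad\text{or}\qquad\|G(\sigma-\rho_*)\|\le\varepsilon L^2.$$

*Proof.* Apply Corollary 7 with $g=G(\eta-\rho')+L^{5/3}$, where $\rho'$ is slightly below $\rho_*$, or is $0$ if $\rho_*=0$. It shows that, for each $\gamma>0$, w.o.p.
$$G(\rho_*-\sigma)\le\gamma L^2.\tag{7}$$
It suffices to prove that $\mathcal E_L(\gamma)$ and (7) imply the dichotomy when $\gamma$ is small and $L$ is large. If not, apply Lemma 11 to a sequence of counterexamples.

Since $\hat\mu>\rho_*$, the limit $\hat U$ is superharmonic. It is thus identically zero or everywhere positive. The first case gives the first alternative. In the second, $\hat\sigma\le\rho_*$ almost everywhere. Along a further subsequence, $L^{-2}G(\rho_*-\sigma)$ converges uniformly to a superharmonic function with zero boundary values. This function is nonpositive by (7), so it is zero. That gives the second alternative. Both cases contradict the choice of the sequence. ∎

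**Proposition 13.** We have $\rho_*=\rho_c$. If $\eta$ is i.i.d. Poisson($\rho$) with $\rho>\rho_c$ and the initial marks are standard, then $\mathbb P(\|u_{\eta,V}\|\ge cL^2)\to1$ for some $c>0$.

*Proof.* Proposition 6 gives $\rho_c\ge\rho_*$. Let $\rho>\rho_*$, $\beta=\min(\rho-\rho_*,1)$ and $V_L=(-L,L)^d\cap\mathbb Z^d$. Add a droplet by setting
$$\eta'=\eta+2\cdot\mathbf 1_{V_{L_0}},\qquad\mu=\rho+2\cdot\mathbf 1_{V_{L_0}}.$$
Let $x_L=u_{\eta',V_L}(0)$, and note that $G_{V_L}1(0)\ge L^2$.

Take $L_0$ large. By (2), Proposition 12 and a union bound, with probability at least $1/2$ both of the following hold.

- For every integer $L\ge L_0$, either $x_L\le\beta L^2/10$ or $x_L\ge\beta L^2/2$.
- The second alternative holds at $L=L_0$, since $\mu-\sigma\ge1$ on $V_{L_0}$.

As $x_L$ is nondecreasing, the second alternative then holds for all $L\ge L_0$.

The law of $\eta'$ is absolutely continuous with respect to that of $\eta$. So with positive probability $\liminf_L L^{-2}u_{\eta,V_L}(0)\ge\beta/2$. In particular $\rho\ge\rho_c$, which proves $\rho_*=\rho_c$.

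By monotonicity in the domain, the event $\{\liminf_L L^{-2}\|u_{\eta,V_L}\|\ge\beta/2\}$ is translation invariant. By ergodicity it has probability one. Since $V$ contains a cube of side proportional to $L$, the last assertion follows. ∎

**Proof of Theorem 1.** If $\|G(\sigma-\rho)\|=o(L^2)$, then $|\sigma|/|V|\to\rho$. To see this, sum by parts against $\psi(\cdot/L)$ with $\psi\in C_c^\infty(\Omega)$, and let $\psi$ approximate $\mathbf 1_\Omega$, using $0\le\sigma\le1$.

(a) Start from any stable configuration $\sigma_0$ and run $2|V|$ steps. By (2), we may take $\mu=\sigma_0+2$. Then $U\ge G1$, which excludes the first alternative of Proposition 12 for small $\varepsilon$. The final density is therefore close to $\rho_c$ w.o.p., uniformly in $\sigma_0$. Now take $\sigma_0$ stationary.

(b) Let $\eta$ consist of $\lfloor t|V|\rfloor$ uniform particles, and take $\mu=t$.

If $t>\rho_c$, choose $\rho\in(\rho_c,t)$. We can couple $\eta$ to dominate a Poisson($\rho$) configuration on $V$ with probability tending to one. Proposition 13 then excludes the first alternative.

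If $t\le\rho_c$, apply Corollary 7 with $\rho=\max(t-\varepsilon,0)$ and $g=G(\eta-\rho)+L^{5/3}$. It gives $\|u\|\le C\varepsilon L^2$. Hence w.o.p. $\|G(t-\sigma)\|\le C'\varepsilon L^2$. ∎

## 7. The point source: proof of Theorem 2

Put $L=n^{1/d}$. Write $B(r)$ for the centred open ball of radius $r$. Define $r_0<R$ by $|B(r_0)|=1/2$ and $|B(R)|=1/\rho_c$. This uses $\rho_c>0$ [RS, SiT]. We stabilize in $V=LB(3R)\cap\mathbb Z^d$ and show that no particle leaves it.

**First stage.** Split the particles into two groups whose sizes differ by at most one. Move each particle in turn until it reaches a site with no settled particle of its own group. All these increments are allowed.

The result is $\eta=\mathbf 1_I+\mathbf 1_{I'}$, where $I$ and $I'$ are internal DLA clusters. By the shape theorem of [LBG], which is elementary for $d=1$, with probability tending to one both clusters lie between lattice balls of radii $(r_0\pm o(1))L$. Condition on first-stage jumps for which this holds. Let $u=u_{\eta,V}$ in the shifted stacks, and take $\mu=\eta$.

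**The limit profile.** Let $W$ be the radial $C^1$ function that vanishes outside $B(R)$ and satisfies
$$\hat\Delta W=\rho_c\mathbf 1_{B(R)}-2\cdot\mathbf 1_{B(r_0)}.$$
Its radial derivative is negative on $(0,R)$, so $W>0$ on $B(R)$.

Define $W_\varepsilon$ in the same way from $\rho_c-\varepsilon$ and $r_0+\varepsilon$, choosing the outer radius so that the right side has integral zero, and then mollify on scale $\varepsilon/2$. As $\varepsilon\to0$, $W_\varepsilon\to W$ uniformly and the radius of its support tends to $R$. For large $L$, the function $g=L^2W_\varepsilon(\cdot/L)$ satisfies $\eta+\Delta g\le\rho_c-\varepsilon/2$. Corollary 7 gives
$$u\le L^2W_\varepsilon(\cdot/L)+CL^{1.9}\quad\text{w.o.p.}\tag{8}$$

Now argue by compactness as in Proposition 12. By (8), we need only consider limits with $\hat U\le W$. Here $\hat\mu=2\cdot\mathbf 1_{B(r_0)}$. On $\{\hat U=0\}$ we have $\hat\mu=\hat\sigma\le1$ almost everywhere, so both vanish there. Thus $\hat\sigma\le\rho_c$ almost everywhere.

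It follows that $W-\hat U$ is subharmonic in $B(R)$ and nonpositive on its boundary. Hence $\hat U=W$ and $\hat\sigma=\rho_c\mathbf 1_{B(R)}$. This proves the inner bound and the convergence of the density, for stabilization in $V$.

**Jumps leave particles behind.** For neighbours $x,y\in V$, we claim that
$$\mathbb P\big(u(x)+u(y)>0\big)\le C\,\mathbb E[\sigma(x)+\sigma(y)].\tag{9}$$
Always increment the first allowed site in a fixed ordering. Suppose that $\sigma(x)=\sigma(y)=0$, that the last jump from the pair is made at $x$, and that $(u(x),u(y))=(j,k)$.

Change $\xi(x,j)$ to $y$ and $s(y,k)$ to $1$. For the SSM this mark is already $1$, because the total number of jumps from each site is even. For ARW the marks are still i.i.d., because the first stage did not use them.

In the original run, $y$ is empty whenever its odometer equals $k$. So the run is unchanged until jump $j$ at $x$. The old $u$ is still a supersolution for the modified stacks. Hence the new odometer also equals $(j,k)$ on the pair, and the new final configuration has a particle at $y$.

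The modification costs at most a constant factor in probability, and its images are disjoint for different $(j,k)$. Summing, and exchanging $x$ and $y$, proves (9).

**The outer bound.** Fix $R<R_1<R_2<2R$. Let $\mathcal A=\{x:R_1L<|x|<2RL\}$ and $m(x)=\mathbb E[u(x)+u(x+e_1)]$. Walking all particles out of $V$ shows that $\mathbb E\|u\|^2\le L^C$. By (8) with $\varepsilon$ small, w.o.p. $u\le CL^{1.9}$ on $\bar{\mathcal A}$.

Optional stopping gives $\Delta\mathbb Eu=\mathbb E\sigma$ on $\bar{\mathcal A}$. With (9), this yields a negligible $\alpha\ge0$ such that
$$\Delta m\ge cL^{-1.9}(m-\alpha)\quad\text{on }\mathcal A.$$
If $\zeta$ is the exit time of simple random walk from $\mathcal A$, it follows that
$$m(x)\le\alpha+L^C\,\mathbb E_x\big[(1+cL^{-1.9})^{-\zeta}\big].$$
For $R_2L\le|x|\le R_2L+2$, the probability that $\zeta\le L^{1.95}$ is negligible. So $m(x)$ is negligible too. Thus w.o.p. no site of this shell makes a jump, and no particle crosses it. In particular, stabilization in $V$ agrees with stabilization in $\mathbb Z^d$. Since $R_2$ can be arbitrarily close to $R$, the theorem follows. ∎

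## 8. Fixed energy: proof of Theorem 3

(a) The tail bound on $\mathbb Z^d$ is Proposition 6.

On the torus, take the largest scale $L_k\le L/2$ from that proof. W.o.p. every $L_k$-cube has an $\varepsilon_k$-barrier of thickness $O(L_k^{1.8})$. Call this event $\mathcal B$. On $\mathcal B$, the gluing in Lemma 5(a) gives $u\le L_k^{1.9}/4$ on the whole torus. The descent from scale $k$ around any site $x$ shows that $u(x)\mathbf 1_{\mathcal B}$ has a stretched-exponential tail, uniformly in $L$. Hence $\mathbb E[T\mathbf 1_{\mathcal B}]\le CL^d$.

(b) Let $\Gamma=\int_0^\infty(P_t-L^{-d})\,dt$ be the Green function of the torus. The usual heat kernel bounds give $|\Gamma(x,y)|\le CL$ and $\sum_y|\Gamma(x,y)|\le CL^2$. The proof of Lemma 1 applies with $\Gamma$ in place of $G_V$.

Fix $\rho'\in(\rho_c,\rho)$. As in (2), there is a constant $A_0$ such that w.o.p.
$$|\eta|\ge\rho'L^d,\qquad\max_x\sum_y|\Gamma(x,y)|(\eta(y)+2)\le A_0L^2.$$
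We work on this event.

Perform allowed increments one at a time, giving priority to a site $x$ that holds more than $\max(\eta(x),1)$ particles. There is never more than one such excess particle. So the configuration $\eta_t$ after $t$ increments satisfies $0\le\eta_t\le\eta+2$.

Put $n_0=\lceil(A_0+2)L^{d+2}\rceil$. For $t\le T$, let $w$ count the increments between times $t$ and $t'=\min(t+n_0,T)$, and let $\bar w$ be its spatial average. Then
$$w-\bar w=\Gamma(\eta_t-\eta_{t'})+\Gamma(\mathsf Dw-\Delta w).$$
By Lemma 1, w.o.p. $\|w-\bar w\|\le(A_0+1)L^2$. In particular $w\le CL^2$, and the noise of $w$ in a fixed $(L-2)$-cube $\Lambda$ is $O(L^{8/5})$.

Suppose $T=t+n_0$. Then $w\ge L^2$, and $w$ is a supersolution for $\eta_t$ in the shifted stacks. By conservation of mass, it leaves density at least $\rho'-o(1)$ in $\Lambda$. Apply Proposition 10 conditionally on the history up to time $t$. It shows that $\mathbb P(T=t+n_0\mid\eta)$ is negligible, uniformly in $t\ge0$. Summing over $t$ gives $\mathbb P(n_0\le T\le e^{L^c})\to0$ for small $c$.

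It remains to exclude $T<n_0$. Cover the torus by the middle halves of boundedly many cubes $V$ of side about $L/2$. By Propositions 12 and 13, in each of them
$$u_{\eta,V}=(\rho-\rho_c)G_V1+o(L^2)$$
in probability. The torus odometer dominates each $u_{\eta,V}$. So with probability tending to one it is at least $c'L^2$ everywhere. If $T<n_0$, it equals the function $w$ above with $t=0$, which satisfies the upper bound and the noise bound. Proposition 10 excludes this case as well. ∎
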